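\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{notation}{Notation}[section]
\numberwithin{equation}{section}
\newcommand{\proofend}{\hfill $\Box$ \medskip}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Cp}{\operatorname{Cap}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}

\title{Splitting of the Landau levels by a potential of variable sign: the equilibrium measure decides the two sides}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We count the eigenvalues which a compactly supported potential of variable sign creates above and below each Landau level. The two counting functions are asymptotically proportional to the parts of the equilibrium measure of the support on which the potential is positive and negative. For piecewise regular potentials, the asymptotic formula holds with a power saving remainder. This answers a question of Pushnitski and Rozenblum, who obtained bounds with undetermined constants when the two signs occupy domains with disjoint convex hulls. Here the two signs may touch, and the potential is arbitrary away from the outer boundary of its support. The same law governs the bound states in a constant magnetic field in three dimensions. The proof uses potential theory and, as in Nguyen's work on cloaking, discards the data on a small set.

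\medskip
\noindent{\bf Key words:} Landau levels, Toeplitz operators, sign changing potentials, three spheres inequality, equilibrium measure.
\end{abstract}

\tableofcontents

\section{Introduction}

The Landau Hamiltonian $H_0=(-i\nabla-A)^2$, with $A(x)=\frac B2(-x_2,x_1)$, describes a charged particle in the plane in a constant magnetic field $B>0$. Its spectrum consists of the Landau levels $\Lambda_q=(2q+1)B$, $q=0,1,\dots$, each of infinite multiplicity. A bounded real potential $V$ with compact support creates a cluster of eigenvalues around each level. For $0<\lambda<B$, let $N_q^+(\lambda)$ and $N_q^-(\lambda)$ be the numbers of eigenvalues of $H=H_0+V$, with multiplicity, in $(\Lambda_q+\lambda,\Lambda_q+B)$ and in $(\Lambda_q-B,\Lambda_q-\lambda)$. Two features make these numbers hard to compute as $\lambda\to0$. The eigenvalues approach $\Lambda_q$ faster than exponentially, out of reach of semiclassical methods. And at this scale the positive and negative parts of $V$ do not decouple, however far apart they are.

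\medskip
Potentials of one sign are well understood. If $V\ge0$ is bounded below by a positive constant on some open set, then $N_q^+(\lambda)\sim|\log\lambda|/\log|\log\lambda|$. This was proved by Raikov and Warzel in \cite{RW} and by Melgaard and Rozenblum in \cite{MR}. Filonov and Pushnitski showed in \cite{FP} that, under a regularity assumption, the next term is determined by the logarithmic capacity of the support. These works reduce the problem to a Toeplitz operator in the Fock space. For a symbol of variable sign, even the fact that this operator has infinite rank is a nontrivial theorem of Luecking \cite{Lu}. The closest result to ours is due to Pushnitski and Rozenblum \cite{PR}. They considered $V=v_+1_{\Omega_+}-v_-1_{\Omega_-}$, where $v_\pm$ lie between positive constants and $\Omega_\pm$ are compact Lipschitz domains with disjoint convex hulls. They proved that the counting functions of the positive and negative eigenvalues of the Toeplitz operator, divided by $|\log\lambda|/\log|\log\lambda|$, lie asymptotically between some constants $0<\delta_\pm\le\Delta_\pm<1$, and applied their results to $H$. They found the constants, equal to $1/2$, only when a Euclidean motion exchanges $\Omega_+$ and $\Omega_-$. They asked for the optimal constants and for their dependence on the domains \cite[Section 1.4]{PR}. We know of no later progress on this question.

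\medskip
In this paper, we answer it, for all Landau levels and for a much larger class of potentials. We use the following notation.

\begin{notation}
We identify $\mR^2$ with $\mC$ and write $B(x,r)$ for an open disc. For a compact set $S$, we denote by $S_r$ its closed $r$-neighborhood, by $\Cp S$ its logarithmic capacity, and by $\mu_S$ its equilibrium measure. The latter is the harmonic measure seen from infinity, and it is carried by the outer boundary of $S$. We set $\dist(x,\emptyset)=+\infty$.
\end{notation}

\begin{notation}\label{not-pair}
Let $V_+$ and $V_-$ be bounded nonnegative functions in the plane with compact supports, not both zero. Let $K^\pm$ be their essential supports, and set
$$
K=K^+\cup K^-,\qquad \mu=\mu_K,\qquad Z_s=\big\{x\in K;\ \dist(x,K^+)<s,\ \dist(x,K^-)<s\big\}.
$$
Let $X_r$ be the compact set of points $x$ such that $V_++V_-\ge e^{-1/r}$ a.e. in $B(x,2r)$, and set
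$$
D_r=(X_r)_r\subset K,\qquad \eps(r)=\log\frac{\Cp K_{4r}}{\Cp D_r}\in[0,+\infty].
$$
The function $\eps$ is nondecreasing. Finally, for $0<\lambda<1$, define $\nu(\lambda)$ by
\begin{equation}\label{def-nu}
\nu\log\frac{\nu}{e\rho}=|\log\lambda|,\qquad\mbox{where }\rho=\frac B2(\Cp K)^2 .
\end{equation}
Thus $\nu(\lambda)\sim|\log\lambda|/\log|\log\lambda|$ as $\lambda\to0$.
\end{notation}

Our main result is proved in Section~\ref{sect-proof}.

\begin{theorem}\label{thm-2d}
Let $V\ne0$ be a bounded real function with compact support in $\mR^2$. Set $V_\pm=\max(\pm V,0)$, and let $q\ge0$.

\smallskip
\noindent i) If $\eps(r)\to0$ as $r\to0$, then
\begin{equation}\label{bounds}
1-\mu(K^\mp)\le\liminf_{\lambda\to0}\frac{N_q^\pm(\lambda)}{\nu(\lambda)}\le\limsup_{\lambda\to0}\frac{N_q^\pm(\lambda)}{\nu(\lambda)}\le\mu(K^\pm).
\end{equation}
In particular, if moreover $\mu(K^+\cap K^-)=0$, then
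\begin{equation}\label{leading}
N_q^\pm(\lambda)=\big(\mu(K^\pm)+o(1)\big)\frac{|\log\lambda|}{\log|\log\lambda|}.
\end{equation}
ii) If, for some $0<a\le1$,
\begin{equation}\label{cond-power}
\eps(r)+\mu(Z_r)=O(r^a)\quad\mbox{as }r\to0,
\end{equation}
then, with $\theta=a^2/80$,
\begin{equation}\label{remainder}
N_q^\pm(\lambda)=\mu(K^\pm)\,\nu(\lambda)+O\big(\nu(\lambda)^{1-\theta}\big).
\end{equation}
The same statements hold for the positive and negative eigenvalues of the Toeplitz operator $PVP$, where $P$ is the projection onto $\ker(H_0-\Lambda_q)$.
\end{theorem}

The assumptions are discussed in Section~\ref{sect-assumptions}. The condition $\eps(r)\to0$ is of the kind used in \cite{FP}. It holds, for example, if $V$ is continuous and $\{V\ne0\}$ has finitely many components. Condition \eqref{cond-power} holds for the potentials of \cite{PR}, with no assumption on the convex hulls. Hence the optimal constants there are
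$$
\delta_\pm=\Delta_\pm=\mu_{\Omega_+\cup\Omega_-}(\Omega_\pm).
$$
Condition \eqref{cond-power} also allows $V$ to change sign along the boundary of its support. For instance, let $V=1$ on a sector of angle $\alpha$ of a disc and $V=-1$ on the rest of the disc. Then the fraction $\alpha/2\pi$ of each cluster lies above the Landau level. This fraction stays the same if the two values are replaced by any others of the same signs, or if $V$ is changed arbitrarily in a smaller concentric disc.

Formula \eqref{remainder} contains all the logarithmic corrections to \eqref{leading}. If $\mu_\pm=\mu(K^\pm)>0$ and $\lambda_n^\pm$ is the $n$-th largest distance from $\Lambda_q$ to an eigenvalue on the corresponding side, it gives
$$
\log\lambda_n^\pm=-\frac n{\mu_\pm}\log\frac{n}{e\rho\,\mu_\pm}+O(n^{1-\theta}\log n).
$$
For $V\ge0$ this refines the remainder $o(n)$ of \cite{FP}. We have not tried to optimize $\theta$. If $\mu(K^+\cap K^-)>0$, the limit in \eqref{bounds} need not exist (Proposition~\ref{pro-sharp}).

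\medskip
In three dimensions, the role of the support is played by its shadow along the magnetic field.

\begin{theorem}\label{thm-3d}
Let $V\ne0$ be a bounded real function with compact support in $\mR^3$, and set $V_\pm(z)=\int_\mR\max(\pm V(z,x_3),0)\,dx_3$ for $z\in\mR^2$. Let $N(\lambda)$ be the number of eigenvalues of $H_0-\partial_3^2+V$ below $B-\lambda$. If $\eps(r)\to0$ and $\mu(K^+\cap K^-)=0$, then
$$
N(\lambda)=\Big(\frac12\mu(K^-)+o(1)\Big)\frac{|\log\lambda|}{\log|\log\lambda|}.
$$
If \eqref{cond-power} holds, then $N(\lambda)=\mu(K^-)\nu(\sqrt\lambda)+O\big(\nu(\sqrt\lambda)^{1-\theta}\big)$.
\end{theorem}

For $V\le0$, the leading term was found in \cite{RW}.

\medskip
One step of our analysis, the discarding of a small set, follows the argument by which Nguyen \cite{Ng} proved that a plasmonic shell cloaks an arbitrary small object touching it (see also \cite{Ng2}). In that work nothing is known about the field near the object. The data on this part of the interface are discarded. A three spheres inequality with partial data shows that the loss in the exponent is arbitrarily small, and the localized part of the field is then removed. Here the small object is the set $Z_s$ where the two signs meet. We prove an inequality with partial data for polynomials (Lemma~\ref{lem-3S}), show that discarding $Z_s$ hardly affects it (Lemma~\ref{lem-exponent}), and remove what is left of the polynomial on $K^-$. This yields a large space of states from which $V_-$ is hidden, whatever its values. The reflections of \cite{Ng} play no role, and we use Green functions rather than conformal maps. The passage between the Fock space and polynomials follows \cite{FP,PR}. In particular, the use of a space of negative states to bound the number of positive eigenvalues comes from \cite{PR}. The discretization of equilibrium measures is classical, see \cite{ST}.

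\medskip
Section~\ref{sect-Toeplitz} contains a general estimate for Toeplitz operators, Theorem~\ref{thm-T}. In Section~\ref{sect-Landau}, we deduce Theorems~\ref{thm-2d} and \ref{thm-3d}, discuss their assumptions, and show that an arbitrary small object has little effect on the splitting.

\section{Toeplitz operators with a symbol of variable sign}\label{sect-Toeplitz}

From now on $B=2$, so that $\rho=(\Cp K)^2$. The general case follows by a dilation, which preserves the assumptions and changes $\nu$ by $O(1)$. Fix $q\ge0$, and let $P$ be the projection onto $\ker(H_0-\Lambda_q)$. Let $\cF$ be the space of entire functions with $\|f\|^2=\int|f|^2e^{-|z|^2}<\infty$. It is well known (see e.g. \cite{FP}) that $f\mapsto(q!)^{-1/2}e^{-|z|^2/2}(\partial-\bar z)^qf$ is an isometry of $\cF$ onto the range of $P$. For a bounded real function $W$ with compact support, the compact operator $PWP$ thus has the quadratic form
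$$
t_W[f]=\frac1{q!}\int_\mC W\,|(\partial-\bar z)^qf|^2e^{-|z|^2},\qquad f\in\cF.
$$
We denote by $n_\pm(\lambda;W)$ the number of eigenvalues of $\pm PWP$ greater than $\lambda$.

Let $V_\pm$ be as in Notation~\ref{not-pair}. Fix $R\ge1$ with $K_4\subset B(0,R)$, and assume that $\eps(r_0)<\infty$ for some $0<r_0\le1$. Set
$$
m^\pm(s)=\mu\big(\{x\in K;\ \dist(x,K^\mp)\ge s\}\big),
$$
so that $m^+(s)+m^-(s)+\mu(Z_s)=1$. We consider parameters $r,s$ with
\begin{equation}\label{cond-rs}
0<s\le1,\qquad 0<r\le\min(r_0,s/16),
\end{equation}
and write
$$
\delta=C_0\sqrt{\eps(r)}/s,\qquad\eta=\mu(Z_s)+\delta .
$$
The constant $C_0\ge1$ depends only on $R$ and is fixed in Lemma~\ref{lem-exponent}.

\begin{theorem}\label{thm-T}
Let $c>0$, and let $W$ be a real function such that
\begin{equation}\label{cond-W}
|W-(V_+-V_-)|\le\tfrac14(V_++V_-).
\end{equation}
There exist $C,\lambda_0>0$ with the following property. If $0<\lambda<\lambda_0$, $\nu=\nu(\lambda)$, and $r,s$ satisfy \eqref{cond-rs} and $r\ge\nu^{-1/20}$, then
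\begin{align}
\frac{n_\pm(c\lambda;W)}\nu&\ge m^\pm(s)-\delta-C\Big(\frac{\eta\log(1/r)}{\log\nu}+\nu^{-1/15}\Big),\label{T-lower}\\
\frac{n_\pm(c\lambda;W)}\nu&\le1-m^\mp(s)+\delta+C\Big(\frac{\eps(r)}{\log\nu}+\nu^{-1/15}\Big).\label{T-upper}
\end{align}
\end{theorem}

The lemmas needed for the proof are collected in the first subsection, and the proof occupies the second. Throughout, $C$ denotes a positive constant independent of $r$, $s$, $\lambda$, and the integer $N$ below.

\subsection{Some auxiliary lemmas}

We first recall some potential theory, see \cite{Ra,ST}. For a compact set $S$ of positive capacity, the Green function
$$
G_S(z)=\int\log|z-a|\,d\mu_S(a)-\log\Cp S
$$
is nonnegative and vanishes on $S$ outside a polar set. If $S\subset S'$, then
\begin{equation}\label{P1}
\mu_S\ge\mu_{S'}|_S\qquad\mbox{and}\qquad\int G_S\,d\mu_{S'}=\log\frac{\Cp S'}{\Cp S}.
\end{equation}
The first relation is the monotonicity of harmonic measure, and the second follows from Fubini's theorem. The function $u=G_S-G_{S'}$ satisfies $\Delta u=2\pi(\mu_S-\mu_{S'})$, and $\int|\nabla u|^2=2\pi\log(\Cp S'/\Cp S)$ by \eqref{P1}. Hence, for every Lipschitz function $\chi$ with compact support,
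\begin{equation}\label{P2}
\Big|\int\chi\,d(\mu_S-\mu_{S'})\Big|\le\|\nabla\chi\|_{L^2}\Big(\log\frac{\Cp S'}{\Cp S}\Big)^{1/2}.
\end{equation}
By an {\it $r$-set} we mean a compact subset of $B(0,R)$ which is a union of closed discs of radius $r$. If $S$ is a nonempty $r$-set, comparison with one of its discs gives
\begin{equation}\label{P3}
G_S(z)\le\log\big(1+\dist(z,S)/r\big).
\end{equation}
In particular, $G_S$ is continuous and vanishes on $S$.

In the next two lemmas, $N$ is an integer larger than a constant depending on $R$, and
\begin{equation}\label{cond-N}
\tfrac12N^{-1/20}\le r\le1,\qquad\omega:=N^{5/6}.
\end{equation}

\begin{lemma}\label{lem-discrete}
Let $S$ be a nonempty $r$-set, let $E\subset S$ be compact, and set $U_E(z)=\int_E\log|z-a|\,d\mu_S(a)$. There is a monic polynomial $\Pi$ with zeros in $E$ such that
$$
N\mu_S(E)-CN^{4/5}\le\deg\Pi\le N\mu_S(E),
$$
$$
\log|\Pi|\le NU_E+\omega\ \mbox{ on }S,\qquad\log|\Pi|\ge NU_E-\omega\ \mbox{ on }\{z\in S;\ \dist(z,E)\ge r\}.
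$$
\end{lemma}

\noindent{\bf Proof.} Set $h=N^{-2/5}$ and $t=\sqrt{hr}$, so that $h\le t\le r$. Split $E$ into at most $CN^{4/5}$ nonempty Borel sets $E_i$ of diameter at most $h$. Choose $a_i\in E_i$, and define
$$
m_i=\lfloor N\mu_S(E_i)\rfloor,\qquad\Pi(z)=\prod_i(z-a_i)^{m_i}.
$$
The bounds on the degree are clear. The function $\ell(w)=\log\max(|w|,t)$ is $t^{-1}$-Lipschitz, and $|\ell|\le C\log N$ in $B(0,2R)$. Thus, for $z\in S$,
$$
\Big|\sum_im_i\ell(z-a_i)-N\int_E\ell(z-a)\,d\mu_S(a)\Big|\le\frac{Nh}t+CN^{4/5}\log N.
$$
Next, $\ell(z-a)$ is the mean of $\log|\zeta-a|$ over the circle $|\zeta-z|=t$, and it is at least $\log|z-a|$. It follows from \eqref{P3} that, for $z\in S$,
$$
0\le\int_E\ell(z-a)\,d\mu_S(a)-U_E(z)\le\frac1{2\pi}\int_0^{2\pi}G_S(z+te^{i\varphi})\,d\varphi\le\frac tr.
$$
We have $Nh/t=Nt/r\le2N^{33/40}$, so the sum of all the errors is at most $\omega$ for large $N$. Finally, $\log|\Pi(z)|\le\sum_im_i\ell(z-a_i)$, with equality if $\dist(z,E)\ge r$. \proofend

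Let $\cP_N$ be the space of polynomials of degree less than $N$. The Bernstein--Walsh inequality states that $|p|\le e^{NG_S}\max_S|p|$ in $\mC$ for $p\in\cP_N$. It is a three circles inequality whose outer circle is at infinity. Here is a version with partial data, in which $p$ is known only on a part $L$ of $S$.

\begin{lemma}\label{lem-3S}
Let $L\ne\emptyset$ and $E$ be $r$-sets with $\dist(L,E)\ge r$, and set $S=L\cup E$. There is a subspace $\cP\subset\cP_N$ of dimension at least $N\mu_S(L)-1$ such that
\begin{equation}\label{3S}
|p(z)|\le e^{2\omega+NG_S(z)}\max_L|p|\qquad\mbox{for }p\in\cP,\ z\in\mC.
\end{equation}
\end{lemma}

\noindent{\bf Proof.} Let $\Pi$ be given by Lemma~\ref{lem-discrete}, and let $\cP$ consist of the products $p=\Pi f$ with $\deg f\le N\mu_S(L)-1$. Then $\cP\subset\cP_N$ has the required dimension. Define $U_L$ in the same way as $U_E$. Since $U_L+U_E=G_S+\log\Cp S$ is continuous and $L$ and $E$ are disjoint, $U_L$ is continuous.

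Let $p\ne0$ and $M=\max_L|p|$. The function $v=\log|f|-NU_L$ is subharmonic in $\mC\setminus L$ and tends to $-\infty$ at infinity. On $L$,
$$
v=\log|p|-\big(\log|\Pi|-NU_E\big)-N\log\Cp S\le\log M+\omega-N\log\Cp S.
$$
By the maximum principle, this bound for $v$ holds in $\mC$. Hence, on $S$,
$$
\log|p|=v+\big(\log|\Pi|-NU_E\big)+N\log\Cp S\le\log M+2\omega.
$$
The Bernstein--Walsh inequality now gives \eqref{3S}. \proofend

We will apply Lemma~\ref{lem-3S} with
\begin{equation}\label{def-LE}
L=\big(\{x\in X_r;\ \dist(x,K^-)\ge s/2\}\big)_r,\qquad E=(K^-)_{4r},\qquad S=L\cup E.
\end{equation}
By \eqref{cond-rs}, these are $r$-sets, $\dist(L,E)\ge r$, and
\begin{equation}\label{V-on-L}
V_+\ge e^{-1/r}\quad\mbox{a.e. in }B(y,r),\mbox{ for every }y\in L.
\end{equation}
The part of $K^+$ close to $K^-$ has been discarded. The next lemma bounds the cost of doing so.

\begin{lemma}\label{lem-exponent}
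One can choose $C_0$, depending only on $R$, such that the following holds under \eqref{cond-rs}. If $L=\emptyset$, then $m^+(s)\le\delta$. Otherwise,
$$
\mu_S(L)\ge m^+(s)-\delta\qquad\mbox{and}\qquad\log\frac{\Cp K}{\Cp S}\le C\eta\log(1/r).
$$
\end{lemma}

\noindent{\bf Proof.} Set $S'=D_r\cup E\supset S$. Choose Lipschitz functions $0\le\chi^\pm\le1$ supported in $B(0,2R)$ which vanish where $\dist(\cdot,K^\mp)\le3s/4$ and equal $1$ at the points of $B(0,R)$ where $\dist(\cdot,K^\mp)\ge s$. We can do this with $2\|\nabla\chi^\pm\|_{L^2}\le C_0/s$, for a constant $C_0$ depending only on $R$. Both $S'$ and $K$ lie between $D_r$ and $K_{4r}$. Comparing each with $K_{4r}$ in \eqref{P2}, we obtain
$$
\int\chi^\pm\,d\mu_{S'}\ge\int\chi^\pm\,d\mu-\delta\ge m^\pm(s)-\delta.
$$
A point of $S'$ at distance more than $3s/4$ from $K^-$ lies in $D_r\setminus E$, and hence in $L$. A point of $S'$ at distance more than $3s/4$ from $K^+$ lies in $E$, because $D_r\subset K^+\cup K^-$. Therefore
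$$
\mu_{S'}(L)\ge m^+(s)-\delta,\qquad\mu_{S'}(E)\ge m^-(s)-\delta,\qquad\mu_{S'}(S'\setminus S)\le2\eta.
$$
The first of these inequalities settles the case $L=\emptyset$. If $L\ne\emptyset$, it gives the bound on $\mu_S(L)$ by \eqref{P1}. By \eqref{P1} and \eqref{P3},
$$
\log\frac{\Cp S'}{\Cp S}=\int_{S'\setminus S}G_S\,d\mu_{S'}\le2\eta\log(1+2R/r).
$$
It remains to note that $\log(\Cp K/\Cp S')\le\eps(r)\le\sqrt{\eps(r_0)}\,\delta$. \proofend

\subsection{Proof of Theorem~\ref{thm-T}}

Write $t_\pm=t_{V_\pm}$ and $t_*=t_++t_-$. In the first two steps, $N$ is large and \eqref{cond-rs} and \eqref{cond-N} hold.

\medskip
\noindent{\bf Step 1: Hiding one sign from the other.} We claim that there are subspaces $\cL^\pm\subset\cP_N$ with
\begin{equation}\label{dim-L}
\dim\cL^\pm\ge N\big(m^\pm(s)-\delta-CN^{-1/15}\big),
\end{equation}
such that, for $p\in\cL^\pm$,
\begin{equation}\label{form-L}
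\pm t_W[p]\ge\frac13t_*[p]\qquad\mbox{and}\qquad t_*[p]\ge\frac{\rho^N}{N!}\,e^{-CN\eta\log(1/r)-C\omega}\|p\|^2.
\end{equation}

By symmetry, it suffices to construct $\cL^+$. Let $L,E,S$ be given by \eqref{def-LE}. If $L=\emptyset$, take $\cL^+=\{0\}$. Otherwise, let $\cP$ be the space in Lemma~\ref{lem-3S}. Cover $K^-$ by at most $Cr^{-2}$ discs $B(y_i,r)$ with $y_i\in K^-$. Let $\cL^+$ consist of those $p\in\cP$ which vanish to order $j=\lceil5\omega\rceil$ at every $y_i$. These are at most $C\omega r^{-2}\le CN^{14/15}$ linear conditions. So \eqref{dim-L} follows from Lemmas~\ref{lem-3S} and \ref{lem-exponent}.

Let $p\in\cL^+$, $M=\max_L|p|$, and $F=(\partial-\bar z)^qp$. Since $B(y_i,4r)\subset S$, inequality \eqref{3S} and the Schwarz lemma give $|p|\le2^{-j}e^{2\omega}M$ in $B(y_i,2r)$. By Cauchy's estimates,
\begin{equation}\label{tminus}
t_-[p]\le Cr^{-2q}4^{-j}e^{4\omega}M^2\le e^{-2\omega}M^2.
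\end{equation}
Next, take $y\in L$ with $|p(y)|=M$. Choose $\phi\in C_c^\infty(B(y,r))$, radial about $y$, with $\int\phi=1$ and $\|\bar\partial^q\phi\|_{L^2}\le Cr^{-q-1}$. We have $\bar\partial^qF=(-1)^qq!\,p$. By the mean value property,
$$
q!\,M=\Big|\int F\,\bar\partial^q\phi\Big|\le Cr^{-q-1}\|F\|_{L^2(B(y,r))}.
$$
Since $1/r\le2N^{1/20}$, we derive from \eqref{V-on-L} that
\begin{equation}\label{tplus}
t_+[p]\ge C^{-1}e^{-1/r}r^{2q+2}M^2\ge e^{-\omega}M^2.
\end{equation}
In particular $t_-[p]\le t_+[p]/4$. Hence, by \eqref{cond-W},
$$
t_W[p]\ge\tfrac34t_+[p]-\tfrac54t_-[p]\ge\tfrac7{16}t_+[p]\ge\tfrac13t_*[p].
$$

It remains to estimate $\|p\|$. We have $e^{G_S(z)}\le(|z|+R)/\Cp S$. Using $2Ru\le u^2/\sqrt N+R^2\sqrt N$, we get
$$
\int_\mC(|z|+R)^{2N}e^{-|z|^2}\le2\pi\int_0^\infty u^{2N+1}e^{-u^2+2Ru}\,du\le N!\,e^{C\sqrt N}.
$$
Thus \eqref{3S} yields $\|p\|^2\le e^{C\omega}N!\,(\Cp S)^{-2N}M^2$. Together with \eqref{tplus} and Lemma~\ref{lem-exponent}, this proves the second inequality in \eqref{form-L}.

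\medskip
\noindent{\bf Step 2: Approximation by polynomials.} We claim that there is a linear map $I_N:\cF\to\cP_N$ such that
\begin{equation}\label{approx}
t_*[f-I_Nf]\le\frac{\rho^N}{N!}\,e^{2N\eps(r)+C\omega}\|f\|^2.
\end{equation}
Apply Lemma~\ref{lem-discrete} with $S=E=K_r$, and set $Q=z^{N-\deg\Pi}\Pi$. This is a monic polynomial of degree $N$ with zeros in $B(0,R)$. On $K_r$,
$$
|Q|\le e^{2\omega}(\Cp K_r)^N\le e^{2\omega+N\eps(r)}\rho^{N/2}.
$$
Let $I_Nf$ be the polynomial which interpolates $f$ at the zeros of $Q$, with multiplicities. Hermite's formula reads
$$
f(z)-I_Nf(z)=\frac{Q(z)}{2\pi i}\int_{|\zeta|=\sqrt N}\frac{f(\zeta)}{Q(\zeta)(\zeta-z)}\,d\zeta,\qquad z\in K_r.
$$
On the circle of integration, $|f|\le e^{N/2}\|f\|$ and $|Q|\ge(\sqrt N-R)^N$. By Stirling's formula,
$$
e^{N/2}(\sqrt N-R)^{-N}\le(N!)^{-1/2}e^{C\sqrt N}.
$$
This bounds $f-I_Nf$ on $K_r$. Cauchy's estimates then bound its first $q$ derivatives on $K$, at the cost of a factor $Cr^{-q}$, and \eqref{approx} follows.

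\medskip
\noindent{\bf Step 3: Counting.} Again it suffices to treat $n_+$. Set $\psi(N)=N\log(N/e\rho)$. Then
$$
\log(N!/\rho^N)=\psi(N)+O(\log N),\qquad\psi(\nu)=|\log\lambda|,
$$
and $\psi'\ge\frac12\log\nu$ on $[\nu/2,\infty)$ for small $\lambda$. Note that \eqref{cond-N} holds for all $N\ge\nu/2$. Let $C_1$ be a large constant.

For the lower bound, set
$$
\xi=C_1\Big(\frac{\eta\log(1/r)}{\log\nu}+\nu^{-1/6}\Big),\qquad N=\lfloor(1-\xi)\nu\rfloor.
$$
We may assume that $\xi\le1/4$, since otherwise the right-hand side of \eqref{T-lower} is negative for large $C$. Then $\psi(N)\le|\log\lambda|-\frac12\xi\nu\log\nu$. If $C_1$ is large enough, \eqref{form-L} gives $t_W[p]>c\lambda\|p\|^2$ for all nonzero $p\in\cL^+$. By the min-max principle, $n_+(c\lambda;W)\ge\dim\cL^+$, and \eqref{T-lower} follows from \eqref{dim-L}.

For the upper bound, set
$$
\xi=C_1\Big(\frac{\eps(r)}{\log\nu}+\nu^{-1/6}\Big),\qquad N=\lceil(1+\xi)\nu\rceil.
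$$
For small $\lambda$ we have $\xi\le1$, and $\psi(N)\ge|\log\lambda|+\frac12\xi\nu\log\nu$. The space $\{f\in\cF;\ I_Nf\in\cL^-\}$ has codimension at most $N-\dim\cL^-$. For $f$ in this space, write $p=I_Nf$ and $g=f-p$. Since $|W|\le\frac54(V_++V_-)$, the first inequality in \eqref{form-L} gives
$$
t_W[f]\le-\tfrac13t_*[p]+\tfrac52t_*[p]^{1/2}t_*[g]^{1/2}+\tfrac54t_*[g]\le6\,t_*[g].
$$
By \eqref{approx}, this is at most $c\lambda\|f\|^2$ if $C_1$ is large enough. Hence $n_+(c\lambda;W)\le N-\dim\cL^-$. Now \eqref{T-upper} follows from \eqref{dim-L} if $\delta\le1$, and from $\dim\cL^-\ge0$ if $\delta>1$. The proof is complete. \proofend

\section{Landau levels in two and three dimensions and related questions}\label{sect-Landau}

We first prove Theorems~\ref{thm-2d} and \ref{thm-3d}. We then show that their assumptions hold for piecewise regular potentials, and that the condition $\mu(K^+\cap K^-)=0$ cannot be dropped. The last subsection concerns small objects.

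\subsection{Proofs of Theorems~\ref{thm-2d} and \ref{thm-3d}}\label{sect-proof}

The reductions to Toeplitz operators below are of the type introduced in \cite{RW,MR}. We include their proofs since $V$ has no sign.

\begin{lemma}\label{lem-reduction}
In the setting of Theorem~\ref{thm-2d}, for small $\lambda$,
$$
n_\pm\big(2\lambda;V\mp\tfrac14|V|\big)-C\le N_q^\pm(\lambda)\le n_\pm\big(\lambda;V\pm\tfrac14|V|\big)+C.
$$
\end{lemma}

\noindent{\bf Proof.} Choose $b\in(1,2)$ such that $E_0=\Lambda_q+b$ is not an eigenvalue of $H$. Up to an additive constant, $N_q^+(\lambda)$ is the number of eigenvalues of $(E_0-H)^{-1}$ above
$$
(b-\lambda)^{-1}=b^{-1}+b^{-2}\lambda',\qquad\mbox{where }\lambda\le\lambda'\le2\lambda.
$$
The top of the essential spectrum of this operator is $b^{-1}$, so the min-max principle applies. With $T=(E_0-H_0)^{-1}$, we have
$$
(E_0-H)^{-1}=T+TYT,\qquad Y=V+V(E_0-H)^{-1}V.
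$$
The operator $|V|^{1/2}(E_0-H)^{-1}|V|^{1/2}$ is compact. Hence there is a self-adjoint operator $Y_0$ of finite rank with
$$
V-\tfrac18|V|\le Y-Y_0\le V+\tfrac18|V|.
$$
Since $T=b^{-1}$ on the range of $P$, testing on this range gives the lower bound.

For the upper bound, set $P'=1-P$. By the Cauchy--Schwarz inequality,
$$
V+\tfrac18|V|\le P\big(V+\tfrac14|V|\big)P+CP'|V|P'.
$$
Thus, up to an operator of finite rank, $(E_0-H)^{-1}$ is bounded above by the direct sum
$$
\Big(b^{-1}+b^{-2}P\big(V+\tfrac14|V|\big)P\Big)\oplus P'\big(T+CT|V|T\big)P'.
$$
On the range of $P'$ we have $T\le(b+4)^{-1}$, and $T|V|T$ is compact. So the second summand has only finitely many eigenvalues above $b^{-1}$, and the upper bound follows.

The proof for $N_q^-$ is the same, with $E_0=\Lambda_q-b$ and the operator $(H-E_0)^{-1}$. \proofend

\noindent{\bf Proof of Theorem~\ref{thm-2d}.} The functions $V$ and $V\pm\frac14|V|$ satisfy \eqref{cond-W}. By Lemma~\ref{lem-reduction}, inequalities \eqref{T-lower} and \eqref{T-upper} hold for $N_q^\pm(\lambda)$ as well as for $n_\pm(\lambda;V)$. Letting $\lambda\to0$ with $r$ and $s$ fixed, we obtain
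\begin{equation}\label{limit-rs}
m^\pm(s)-\delta\le\liminf_{\lambda\to0}\frac{N_q^\pm(\lambda)}{\nu(\lambda)}\le\limsup_{\lambda\to0}\frac{N_q^\pm(\lambda)}{\nu(\lambda)}\le1-m^\mp(s)+\delta.
\end{equation}
In case i), let $r\to0$, so that $\delta\to0$. Then let $s\to0$, so that $m^\pm(s)\to1-\mu(K^\mp)$. This gives \eqref{bounds}. If $\mu(K^+\cap K^-)=0$, then $\mu(K^+)+\mu(K^-)=1$, and \eqref{leading} follows.

In case ii), take $r=\nu^{-1/20}$ and $s=r^{a/4}$. Then \eqref{cond-rs} holds for small $\lambda$, and
$$
\delta\le Cr^{a/4},\qquad\mu(Z_s)\le Cr^{a^2/4}=C\nu^{-\theta},\qquad\log(1/r)\le\log\nu.
$$
Moreover,
$$
\mu(K^\pm)-\mu(Z_s)\le m^\pm(s)\le1-m^\mp(s)\le\mu(K^\pm)+\mu(Z_s).
$$
Hence \eqref{remainder} follows from \eqref{T-lower} and \eqref{T-upper}. \proofend

\noindent{\bf Proof of Theorem~\ref{thm-3d}.} Take $q=0$, and let $P$ act in the variable $z$. Set $\kappa=\sqrt\lambda$, and let $h$ be the quadratic form of $H_0-\partial_3^2+V-B+\kappa^2$. We show that, for small $\kappa$,
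\begin{equation}\label{reduction-3d}
n_-(3\kappa;V_+-V_-)\le N(\lambda)\le n_-\big(\kappa;\tfrac34V_+-\tfrac54V_-\big)+C.
\end{equation}
Both symbols satisfy \eqref{cond-W}. The conclusion then follows from Theorem~\ref{thm-T} as in the previous proof, with $\nu(\kappa)$ in place of $\nu(\lambda)$.

Choose $l$ such that $V=0$ for $|x_3|>l$. For $\phi$ in the range of $P$ and $u=\phi(z)\min(1,e^{-\kappa(|x_3|-l)})$, we have
$$
h[u]=(2\kappa+2l\kappa^2)\|\phi\|_{L^2}^2+\int_{\mR^2}(V_+-V_-)|\phi|^2.
$$
This gives the first inequality in \eqref{reduction-3d}.

For the second, let $u$ be in the form domain, and set
$$
\phi=(Pu)(\cdot,0),\qquad v=u-\phi=(Pu-\phi)+P'u,
$$
$$
\mathcal E[u]=\tfrac12\|\partial_3Pu\|_{L^2}^2+\big\langle(H_0-\partial_3^2-B)P'u,P'u\big\rangle.
$$
The one-dimensional trace inequality gives $\frac12\|\partial_3Pu\|_{L^2}^2+\kappa^2\|Pu\|_{L^2}^2\ge\kappa\|\phi\|_{L^2}^2$. Also, $V|u|^2\ge(V-\frac14|V|)|\phi|^2-5|V||v|^2$ pointwise. Hence
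\begin{equation}\label{h-lower}
h[u]\ge\kappa\|\phi\|_{L^2}^2+\int_{\mR^2}\big(\tfrac34V_+-\tfrac54V_-\big)|\phi|^2+\mathcal E[u]-5\int_{\mR^3}|V||v|^2.
\end{equation}
The map $u\mapsto|V|^{1/2}v$ is compact from the norm $\mathcal E^{1/2}$ into $L^2$. Indeed, $\mathcal E^{1/2}$ controls the local $H^1$ norms of $P'u$. And on $K\times(-l,l)$, the function $Pu-\phi$ is obtained from $\partial_3Pu$ by the tensor product of two compact operators, namely $1_KP$ and integration from $0$ in $x_3$. So the sum of the last two terms in \eqref{h-lower} is nonnegative on a subspace of finite codimension which does not depend on $\kappa$. The sum of the first two is nonnegative under $n_-(\kappa;\frac34V_+-\frac54V_-)$ linear conditions on $\phi$. This proves \eqref{reduction-3d}. \proofend

\subsection{A remark on the assumptions}\label{sect-assumptions}

The union $D^*$ of the sets $D_r$ is the open set of points near which $V_++V_-$ is bounded below by a positive constant. The condition $\eps(r)\to0$ means that $\Cp D^*=\Cp K$. It holds if $D^*$ is dense in $K$ and has finitely many components. Indeed, the decreasing limit of $G_{D_r}$ is subharmonic and vanishes on $D^*$. It then vanishes on $K$, since a connected set with more than one point is thin at no point of its closure \cite[Section 3.8]{Ra}. So this limit is at most $G_K$, and $\Cp D^*\ge\Cp K$.

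\medskip
Here is a sufficient condition for \eqref{cond-power}. It restricts $V_\pm$ only near the boundary of their support.

\begin{proposition}\label{pro-class}
Let $D$ be a finite union of bounded Lipschitz domains with disjoint closures, and let $V_\pm=0$ outside $D$. Let $Z\subset\partial D$ be a nonempty finite set, $d(x)=\dist(x,Z)$, $k\ge1$, and $c>0$. Assume that, for every $x\in\partial D\setminus Z$, one of the functions $V_\pm$ vanishes a.e. in $B(x,c\,d(x)^k)$, and the other is at least
$$
\exp\Big(-c^{-1}\big(d(x)\dist(y,\partial D)\big)^{-k}\Big)\qquad\mbox{at a.e. }y\in D\cap B(x,c\,d(x)^k).
$$
Then \eqref{cond-power} holds for some $a>0$.
\end{proposition}

This covers the potentials of \cite{PR} and piecewise constant potentials on polygons whose union is Lipschitz. It also covers $V=v1_D$, where $v$ is H\"older continuous and $v|_{\partial D}$ has finitely many zeros, all of finite order.

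\medskip
\noindent{\bf Proof.} We use the classical consequence of Koebe's theorem that
\begin{equation}\label{Koebe}
G_\gamma(z)\le C\big(\dist(z,\gamma)/\operatorname{diam}\gamma\big)^{1/2}
\end{equation}
for every continuum $\gamma$. We have $\partial D\subset K\subset\bar D$, so $\mu$ is carried by $\partial D$. By \eqref{Koebe}, $G_K\le C\dist(\cdot,\partial D)^{1/2}$. Jensen's formula then gives $\mu(B(x,t))\le C\sqrt t$ for $x\in\partial D$. By assumption, every $x\in Z_s\cap\partial D$ satisfies $c\,d(x)^k<s$. Hence $\mu(Z_s)\le Cs^{1/(2k)}$.

Let $t$ be small and $r=t^{k(k+2)+1}$. Remove from $\partial D$ arcs of length at most $Ct$ around the points of $Z$, so that $d\ge t$ on what remains. Push the remaining curves into $D$ for the time $t^{k+1}$, along a smooth vector field transversal to $\partial D$. We obtain continua of diameter at least $1/C$, whose points are at distance comparable to $t^{k+1}$ from $\partial D$. Every point of $\partial D$ is within $Ct$ of one of them. In the $2r$-neighborhood of these continua,
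$$
V_++V_-\ge\exp\big(-Ct^{-k(k+2)}\big)\ge e^{-1/r},
$$
so they lie in $D_r$. By \eqref{Koebe}, $G_{D_r}\le C\sqrt t$ on $(\partial D)_{4r}$, and this set carries $\mu_{K_{4r}}$. It follows from \eqref{P1} that $\eps(r)\le C\sqrt t$. \proofend

If both signs accumulate at the outer boundary, the two bounds in \eqref{bounds} can be attained by a single potential.

\begin{proposition}\label{pro-sharp}
Let $q\ge0$. There is a radial $V\in C_c^\infty(\mR^2)$ with $\eps(r)\to0$ and $\mu(K^+\cap K^-)=1$ such that, for both signs,
$$
\liminf_{\lambda\to0}\frac{N_q^\pm(\lambda)}{\nu(\lambda)}=0\qquad\mbox{and}\qquad\limsup_{\lambda\to0}\frac{N_q^\pm(\lambda)}{\nu(\lambda)}=1.
$$
\end{proposition}

\noindent{\bf Proof.} For $j\ge1$, let $\phi_j\ge0$ be smooth, radial, and positive exactly where $1-2^{-j}<|z|<1-2^{-j-1}$. We take $V=\sum_j(-1)^jc_j\phi_j$, with $c_j>0$ so small that $V$ is smooth and $\|V\|_\infty<B/2$. Then $\Cp D^*=\Cp K=1$, and $\mu$ is carried by the unit circle, which lies in $K^+\cap K^-$.

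The $c_j$ are chosen inductively. The $j$-th partial sum $V^{(j)}$ satisfies \eqref{leading}, with coefficient $1$ for the sign $(-1)^j$ and $0$ for the other sign. Choose $\lambda_j<1/j$ so small that the ratios of $N_q^\pm(\lambda;V^{(j)})$ to $|\log\lambda|/\log|\log\lambda|$ are within $1/j$ of their limits for $\lambda\le2\lambda_j$. Then require the later coefficients to be so small that $\|V-V^{(j)}\|_\infty\le\lambda_j/2$. The spectra of all these operators lie within $B/2$ of the Landau levels, and so
$$
N_q^\pm(2\lambda_j;V^{(j)})\le N_q^\pm(\lambda_j;V)\le N_q^\pm(\lambda_j/2;V^{(j)}).
$$
The conclusion follows from this and \eqref{bounds}. \proofend

\subsection{A remark on small objects}

We end with a counterpart of the cloaking theorem of \cite{Ng}. A small object has little effect on the splitting, however strong or irregular it is, and even if it touches the outer boundary of the support.

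\begin{proposition}\label{pro-object}
Let $V$ be as in Theorem~\ref{thm-2d}, with $\eps(r)\to0$ and $\mu(K^+\cap K^-)=0$. Let $x_0\in\mR^2$ and $\gamma>0$. There exists $t>0$ such that, for every $q\ge0$ and every bounded real function $\widetilde V$ equal to $V$ outside $B(x_0,t)$,
$$
\limsup_{\lambda\to0}\Big|\frac{N_q^\pm(\lambda;\widetilde V)}{\nu(\lambda)}-\mu(K^\pm)\Big|\le\gamma.
$$
\end{proposition}

\noindent{\bf Proof.} We mark with a tilde the quantities attached to $\widetilde V$. For $t\le1$, the radius $R$, and hence $C_0$, can be chosen independently of $\widetilde V$. Both $K$ and $\widetilde K$ lie in $K\cup\overline{B(x_0,t)}$, whose capacity tends to $\Cp K$ as $t\to0$. Every compact subset of $D^*\setminus\{x_0\}$ lies in $\widetilde D^*$ for small $t$, and such subsets have capacity arbitrarily close to $\Cp K$. Therefore, as $t\to0$ and uniformly in $\widetilde V$, the number $\lim_{r\to0}\widetilde\eps(r)$ tends to $0$. By \eqref{P2}, we also have $\widetilde\mu\to\mu$ weakly, uniformly in $\widetilde V$.

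Since $\widetilde K^\mp\subset K^\mp\cup\overline{B(x_0,t)}$, it follows that, for fixed $s$,
$$
\liminf_{t\to0}\,\inf_{\widetilde V}\widetilde m^\pm(s)\ge\mu\big(\{x;\ \dist(x,K^\mp\cup\{x_0\})>2s\}\big).
$$
The right-hand side tends to $\mu(K^\pm)$ as $s\to0$, because $\mu$ has no atoms. We apply \eqref{limit-rs} to $\widetilde V$, choosing first $s$, then $t$, and then $r$ small. Since $\widetilde\nu(\lambda)\sim\nu(\lambda)$, this gives the conclusion. \proofend

\end{document}
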